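\documentclass{article}

\usepackage{enumerate}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\Mid}{mid}

\begin{document}

\title{Large scale Ricci curvature and the parabolic Harnack inequality on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the random walk on a graph of bounded degree does not expand the Wasserstein distance $W_p$, for some $p>1$ and at some scale of space and time. We prove that the graph satisfies volume doubling and the Poincar\'e inequality, with constants depending only on the degree and the scale. Gaussian heat kernel bounds and the parabolic Harnack inequality follow. This settles the volume doubling problem for Ollivier curvature of every order $p>1$, with no restriction on triangles. It also covers all graphs of non-negative large scale Ricci curvature in the sense of Kempton, Lippner and M\"unch. The proof finds Pl\"unnecke's commutative graphs inside optimal transport plans.
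\end{abstract}

\section{Introduction}

A manifold of non-negative Ricci curvature satisfies volume doubling and a Poincar\'e inequality on all balls. These two properties govern its heat flow, and the same is true on graphs, where they are equivalent to Gaussian heat kernel bounds and to the parabolic Harnack inequality~\cite{Del}. Deriving them is therefore a basic test for any discrete notion of curvature. For curvature defined by optimal transport~\cite{Oll}, the question of volume comparison is Problem~L of Ollivier's survey~\cite{OllSurvey}.

There has been rapid progress on graphs of bounded degree. Under the Bakry--Emery condition $CD(0,\infty)$, both properties were proved by Guo, Huang and Huang~\cite{GHH}. Under non-negative Ollivier curvature, Salez~\cite{Sal} ruled out expanders, and polynomial growth was then established in~\cite{BHM,BCH,DLZ}. Bai and Cheng~\cite{BC} proved volume doubling for triangle-free graphs, and for graphs with finitely many triangles with a constant depending on their position.

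All these results look at curvature on the scale of a single edge, where even the hexagonal lattice is negatively curved. Kempton, Lippner and M\"unch~\cite{KLM} removed this defect by introducing a curvature $K_R$ that depends on a radius $R$. They derived gradient estimates, a Buser inequality and a Harnack inequality for eigenfunctions. Their paper does not address volume comparison or heat kernel bounds.

In this paper we prove doubling and the Poincar\'e inequality under a condition that is implied by $K_R\ge0$. We ask only that the walk, observed at some scale of space and time, does not expand $W_p$ for some $p>1$. On manifolds this condition does not depend on $p$ and is equivalent to non-negative Ricci curvature~\cite{RS}. On graphs the endpoint $p=1$ is weaker. We do not settle that endpoint in general, and our theorem does not contain the one in~\cite{BC}.

Section~\ref{sec:curvature} defines the curvature condition and Section~\ref{sec:results} states the main theorem. Section~\ref{sec:criteria} gives criteria for the condition, and Section~\ref{sec:commutative} describes the combinatorial tool behind the proof. The proofs are collected in Section~\ref{sec:proofs}.

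\subsection{Notation}

Let $G=(V,E)$ be a connected graph, finite or infinite, with distance $d$ and closed balls $B(x,r)$. As in~\cite{KLM} we write
\[
|\nabla_R g|(x)=\max_{d(x,y)\le R}|g(y)-g(x)|,
\qquad\text{and we put}\qquad
d_R(x,y)=\lceil d(x,y)/R\rceil .
\]
Thus $d_R$ is the distance in the graph obtained by joining all vertices at distance at most $R$.

Let $q\ge 2$ be an integer. A \emph{$q$-walk} on $G$ is a Markov kernel $P$ such that
\begin{enumerate}[(a)]
\item $P(x,y)>0$ if and only if $d(x,y)\le1$, and all entries of $P$ are multiples of $1/q$;
\item $m(x)P(x,y)=m(y)P(y,x)$ for a measure $m$ with $1\le m(x)\le q$ for all $x$.
\end{enumerate}
If $G$ has degrees at most $D$, there are two standard examples. One is $P=I+\Delta/(2D)$, where $\Delta g(x)=\sum_{y\sim x}(g(y)-g(x))$, with $m\equiv1$ and $q=2D$. The other is the half-lazy simple random walk, with $m=\deg$ and $q=2\cdot D!$.

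\subsection{The curvature condition}\label{sec:curvature}

\begin{definition}\label{def:curv}
Let $1\le p\le\infty$ and let $R,T\ge1$ be integers. The walk $P$ has \emph{non-negative $W_p$-curvature at scale $(R,T)$} if, whenever $d(x,y)\le R$, there is a coupling $(X,Y)$ of $P^T(x,\cdot)$ and $P^T(y,\cdot)$ with
\[
\|d_R(X,Y)\|_{L^p}\le1 .
\]
\end{definition}

The condition is local, and it becomes weaker as $p$ decreases. For $R=T=1$ it is non-negative Ollivier curvature when $p=1$, and non-negative Ollivier sectional curvature when $p=\infty$. For finite $p$ the coupled walks may move apart.

\subsection{Doubling, Poincar\'e and Harnack inequalities}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $P$ be a $q$-walk with non-negative $W_p$-curvature at scale $(R,T)$ for some $p>1$. There is a constant $C=C(q,R,T)$ such that the following hold for every ball $B=B(x,r)$.
\begin{enumerate}[(i)]
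\item $m(B(x,2r))\le C\,m(B)$.
\item For every $g:V\to\R$, with $g_B$ its mean over $B$ with respect to $m$,
\[
\sum_{y\in B}|g(y)-g_B|^2m(y)\le Cr^2\sum_{y,z\in B(x,2r)}m(y)P(y,z)\,(g(y)-g(z))^2 .
\]
\end{enumerate}
\end{theorem}

The constant does not depend on $p$. Curvature alone does not force (i): a walk on $\Z$ with constant drift satisfies Definition~\ref{def:curv} with $p=\infty$, and its reversible measure grows exponentially.

\begin{corollary}\label{cor:harnack}
Under the assumptions of Theorem~\ref{thm:main} the following hold, with positive constants depending only on $q,R,T$.
\begin{enumerate}[(i)]
\item For $n\ge\max(1,d(x,y))$,
\[
\frac{c\,m(y)}{m(B(x,\sqrt n))}\,e^{-Cd(x,y)^2/n}\le P^n(x,y)\le\frac{C\,m(y)}{m(B(x,\sqrt n))}\,e^{-c\,d(x,y)^2/n}.
\]
\item The scale-invariant parabolic and elliptic Harnack inequalities hold.
\item If $G$ is finite with at least two vertices, then its relaxation time and its mixing time are both comparable to $\operatorname{diam}(G)^2$.
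\end{enumerate}
\end{corollary}

\subsection{Criteria and examples}\label{sec:criteria}

Following~\cite{KLM}, a \emph{$y\to x$ $R$-transport map} is an injection $\phi:A\to B(x,1)$, where $B(y,1)\setminus B(x,R)\subset A\subset B(y,1)$, such that $d(z,\phi(z))\le R$ for all $z\in A$. It has \emph{defect zero} if $B(x,1)\setminus\phi(A)\subset B(y,R)$. By~\cite[Theorem~1.12]{KLM} the following are equivalent for $d(x,y)\le R$: both $K_R(x,y)$ and $K_R(y,x)$ are non-negative; transport maps exist in both directions; there is a transport map of defect zero. The quadratic and exponential curvatures of~\cite{KLM} are non-negative under the same condition.

\begin{theorem}\label{thm:criteria}
Let $G$ have degrees at most $D$. In each of the following cases the assumptions of Theorem~\ref{thm:main} hold with $T=1$. In (i) and (ii) the walk is $P=I+\Delta/(2D)$ and one can take $p=\infty$.
\begin{enumerate}[(i)]
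\item $K_R(x,y)\ge0$ whenever $d(x,y)\le R$.
\item $R\ge2$, and $\|\nabla_Re^{t\Delta}g\|_\infty\le\|\nabla_Rg\|_\infty$ for all bounded $g$ and all $t\ge0$.
\item $R=1$, the $q$-walk $P$ has non-negative Ollivier curvature, and every edge of curvature exactly zero admits a coupling that stays at distance at most $1$.
\end{enumerate}
\end{theorem}

So for $R\ge2$ each of the four gradient estimates considered in~\cite{KLM}, with $K=0$, implies the parabolic Harnack inequality. In (iii) nothing further is required of the positively curved edges, however many triangles contain them.

For example, (i) holds with $R=1$ on every Cayley graph whose generating set is invariant under conjugation. It holds with $R=2$ on every cubic graph in which each path of length two lies on a cycle of length at most six. Indeed, for such a path $x,v,y$, send the neighbour of $y$ off the cycle to $v$. The other neighbour of $y$ different from $v$ either lies in $B(x,2)$ or can be sent to the second neighbour of $x$ on the cycle. This class contains the hexagonal lattice and all fullerenes, and it does not require planarity.

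In case (i) we also obtain a monotonicity statement of Bishop--Gromov type.

\begin{theorem}\label{thm:BG}
If $G$ has degrees at most $D$ and $K_R\ge0$, then there is an integer $n=n(D,R)$ such that $|B(o,kR)|\big/\binom{k+n}{n}$ is non-increasing in $k\ge0$, for every $o\in V$.
\end{theorem}

\subsection{Commutative graphs}\label{sec:commutative}

A \emph{layered graph} has finite layers $V_0,V_1,\dots$, arcs $x\to y$ going from one layer to the next, and a positive vertex measure $m$. Each arc carries positive rates $Q(x,y)$ and $Q(y,x)$ with $m(x)Q(x,y)=m(y)Q(y,x)$. We write $\In(Z)$ and $\Out(Z)$ for the in- and out-neighbours of a set $Z$, and $\Mid(W,Z)=\Out(W)\cap\In(Z)$.

\begin{definition}\label{def:comm}
A layered graph is \emph{commutative} if for every arc $x\to y$, every $Z\subset\Out(y)$ and every $W\subset\In(x)$,
\begin{equation}\label{eq:comm}
Q(y,Z)\le Q(x,\Mid(x,Z))\qquad\text{and}\qquad Q(x,W)\le Q(y,\Mid(W,y)).
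\end{equation}
\end{definition}

When all weights equal one, this is by Hall's theorem the notion that Pl\"unnecke introduced to study sumsets~\cite{Plu,Pet}. Commutativity passes to every induced subgraph that contains all directed paths between its vertices. Pl\"unnecke's inequality is a dimension-free log-concavity statement. We need the following dimensional counterpart.

\begin{theorem}\label{thm:shadow}
Consider a commutative graph in which every vertex outside $V_0$ has an in-neighbour. Suppose that all rates are multiples of $\delta$, where $1/\delta$ is an integer, and that $Q(x,\In(x))\le1$ and $Q(x,\Out(x))\le1$ for all $x$. Suppose also that, for some integer $J\ge1$ and every $x$, the vertices reached from $x$ by $J$ arcs have total measure less than $(1+\delta)^Jm(x)$. Then, with $N=5J\delta^{-4}$,
\[
m(Z)\le\Big(1+\frac Nn\Big)\,m(\In(Z))\qquad\text{for all }n\ge1\text{ and }Z\subset V_n .
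\]
\end{theorem}

Theorem~\ref{thm:main} is proved as follows. Under Definition~\ref{def:curv} the geodesics from a fixed vertex need not form a commutative graph, because the coupling may stretch some edges. We therefore transport optimally between two sets of small boundary. The Laplacian of the Kantorovich potential decreases along transport geodesics, takes discrete values, and has small mean on both sets. Hence it is \emph{constant} along at least half of the geodesics. Since $p>1$, the coupling cannot stretch these, and they lie in a commutative graph. Theorem~\ref{thm:shadow} then gives doubling, and Pl\"unnecke's theorem on separating sets gives the Poincar\'e inequality.

Several ingredients come from earlier work. Lemma~\ref{lem:growth} is the argument of Ding, Liu and Zhou~\cite{DLZ}. Lemma~\ref{lem:cut} is a weighted form of the main step in Pl\"unnecke's inequality, and sorting vertices by degree is the method of Petridis~\cite{Pet}. Bai and Cheng~\cite{BC} repeatedly keep the vertices whose out-degree exceeds their in-degree, and stop this process by polynomial growth; the last step in our proof of Theorem~\ref{thm:shadow} is of the same kind. The use of Kantorovich potentials and of transport with bounded density has continuous antecedents in~\cite{Kla,Raj}.

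\section{Proofs}\label{sec:proofs}

\subsection{Commutative graphs}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
Call a set $A$ \emph{closed} if $\In(A)\subset A$. Put
\[
u_A(x)=Q(x,A\cap\Out(x)),\qquad b(x)=Q(x,\In(x)).
\]
By~\eqref{eq:comm}, $b$ is non-decreasing along arcs, and $u_A$ is non-increasing along arcs when $A$ is closed. Both take values in $\delta\Z\cap[0,1]$, and $b\ge\delta$ outside $V_0$. For closed $A$ and $n\ge1$ let
\[
\lambda_n(A)=\max_{\emptyset\ne Z\subset A\cap V_n}\frac{m(Z)}{m(\In(Z))},\qquad N(A)=\sup_{n\ge1}\,n\,(\lambda_n(A)-1)_+ ,
\]
with $\lambda_n(A)=0$ if $A\cap V_n$ is empty. Reversibility gives $\delta\,m(Z)\le\sum_Zmb\le m(\In(Z))$, so $\lambda_n(A)\le1/\delta$.

Fix an integer $1\le k\le1/\delta$ and a closed set $A$ on which $b\le k\delta$. The sets
\[
A'=\{x\in A:b(x)<k\delta\},\qquad A''=\{x\in A:u_A(x)>k\delta\}
\]
are closed. We claim that
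\begin{equation}\label{eq:recursion}
N(A)\le\max\{N(A'),N(A'')\}+5\delta^{-3}.
\end{equation}

Let $M$ be the maximum on the right, which we may assume finite, and let $L=M+5\delta^{-3}$. We prove $\lambda_n(A)\le1+L/n$ by induction on $n$. This is clear for $n=1$. Suppose that it holds for $n$ and fails for $n+1$. Write
\[
\lambda=\lambda_{n+1}(A)=1+\ep,\qquad\lambda'=1+L/n .
\]
Since $\ep>L/(n+1)$, we have $\lambda'-\lambda<\ep/n$ and $\lambda'<2\lambda\le2/\delta$.

Let $Z\subset A\cap V_{n+1}$ attain $\lambda$, and put $X=\In(Z)$ and $Y=\In(X)$. Let $u=u_F$, where $F\subset A$ is the smallest closed set containing $Z$. Counting arcs from both ends gives
\[
e_+:=\sum_Zmb=\sum_Xmu,\qquad e_-:=\sum_Xmb=\sum_Ymu .
\]
For $0\le s<1$ define
\begin{align*}
\alpha(s)&=\lambda\,m(X\cap\{b\le s\})-m(Z\cap\{b\le s\}),\\
\beta(s)&=\lambda'\,m(Y\cap\{u>s\})-m(X\cap\{u>s\}).
\end{align*}
The sets $\{b\le s\}$ and $\{u>s\}$ are closed, so $\alpha,\beta\ge0$. Since $m(Z)=\lambda\,m(X)$,
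\begin{equation}\label{eq:slack}
\int_0^1\alpha=e_+-\lambda e_-,\qquad\int_0^1\beta=\lambda'e_--e_+ .
\end{equation}
The sum of these integrals is $(\lambda'-\lambda)e_-\le\ep\,m(X)/n$. Both functions are constant on the intervals $[j\delta,(j+1)\delta)$. Hence
\begin{equation}\label{eq:pointwise}
\alpha(s),\ \beta(s)\le\frac{\ep\,m(X)}{\delta n}\qquad(0\le s<1).
\end{equation}

Let $X'=X\cap A'$ and $X''=X\cap\{u>k\delta\}\subset A''$. On the rest of $X$ we have $u\le k\delta=b$. Using the first identity in~\eqref{eq:slack}, we get
\[
m(X')+m(X'')\ge\sum_Xm(u-b)=e_+-e_-\ge\ep\,e_-\ge\ep\delta\,m(X).
\]
So one of $X'$ and $X''$ has measure at least $\ep\delta\,m(X)/2$. Put $\theta=2/(\delta^2n)$.

If it is $X'$, then~\eqref{eq:pointwise} at $s=(k-1)\delta$ gives $m(Z\cap A')\ge(\lambda-\theta)\,m(X')$. As $\In(Z\cap A')\subset X'$, it follows that
\[
1+\frac M{n+1}\ge\lambda-\theta>1+\frac L{n+1}-\theta .
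\]
Thus $L-M<(n+1)\theta\le4\delta^{-2}$, a contradiction.

If it is $X''$, then $k\delta<1$, and~\eqref{eq:pointwise} at $s=k\delta$ gives
\[
\lambda'\,m(\In(X''))\le(1+\theta)\,m(X'')\le(1+\theta)(1+M/n)\,m(\In(X'')).
\]
Thus $L-M\le n\theta(1+M/n)\le n\theta\lambda'\le4\delta^{-3}$, again a contradiction. This proves~\eqref{eq:recursion}.

Now keep $k$ fixed and put $A_0=A$ and $A_{j+1}=A_j''$. We claim that $A_J$ is empty. From a vertex of $A_{j+1}$ the arcs into $A_j$ have total rate at least $(k+1)\delta$. So if $x\in A_J$, the directed paths of length $J$ from $x$ inside $A$ have total weight at least $((k+1)\delta)^J$, the weight of a path being the product of its rates. The reversed paths of length $J$ from a vertex of $A$ have total weight at most $(k\delta)^J$. By reversibility, the endpoints of our paths have measure at least
\[
(1+1/k)^Jm(x)\ge(1+\delta)^Jm(x),
\]
contrary to the assumption on $J$.

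Let $N_k$ be the supremum of $N(A)$ over closed sets on which $b\le k\delta$. Then $N_0=0$. Applying~\eqref{eq:recursion} to $A_{J-1},\dots,A_0$ gives $N_k\le N_{k-1}+5J\delta^{-3}$. Therefore $N_{1/\delta}\le5J\delta^{-4}$.
\end{proof}

We record a standard consequence. Theorem~\ref{thm:shadow} implies that $m(V_n)/\binom{n+N}{N}$ is non-increasing. Summing numerators and denominators shows that
\begin{equation}\label{eq:BG}
\frac{m(V_0\cup\dots\cup V_n)}{\binom{n+N+1}{N+1}}\quad\text{is non-increasing in }n.
\end{equation}

In a layered graph with layers $V_0,\dots,V_h$, a set is \emph{separating} if it meets every directed path from $V_0$ to $V_h$.

\begin{lemma}\label{lem:cut}
In a commutative graph with layers $V_0,\dots,V_h$, some separating set of minimal measure is contained in $V_0\cup V_h$.
\end{lemma}

\begin{proof}
Among the separating sets of minimal measure choose $S$ minimizing $\sum_ii\,m(S\cap V_i)$. Suppose that $Z=S\cap V_i$ is non-empty for some $0<i<h$. Let $X\subset V_{i-1}$ consist of the vertices reached from $V_0$ by a path avoiding $S$. Let $Y\subset V_{i+1}$ consist of the vertices from which such a path leads to $V_h$. Since $S$ is separating and minimal, $Z=\Mid(X,Y)$.

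A non-empty set $Z'\subset Z$ can be replaced in $S$ by $X\cap\In(Z')$, or by $Y\cap\Out(Z')$, and the result is still separating. By the choice of $S$,
\[
m(X\cap\In(Z'))>m(Z'),\qquad m(Y\cap\Out(Z'))\ge m(Z').
\]
In the commutative subgraph on $X\cup Z\cup Y$, let $u$ and $b$ be the total rates to out-neighbours and to in-neighbours. By~\eqref{eq:comm}, $u$ does not increase along arcs from $X$ to $Z$, and $b$ does not decrease along arcs from $Z$ to $Y$. Also $u>0$ on $Z$. Applying the two inequalities to $Z'=Z\cap\{u>s\}$ and to $Z'=Z\cap\{b>s\}$ respectively, and integrating in $s$, gives
\[
\sum_Xmu>\sum_Zmu=\sum_Ymb\ge\sum_Zmb=\sum_Xmu ,
\]
which is impossible.
\end{proof}

\subsection{Flat geodesics}\label{sec:flat}

From here until the end of Section~\ref{sec:poincare} we assume the hypotheses of Theorem~\ref{thm:main}. We may take $1<p<\infty$. All constants depend only on $q,R,T$. Put
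\[
\rho=d_R,\qquad\Pi=P^{RT},\qquad\delta=q^{-RT},\qquad B_r(o)=\{x:\rho(o,x)\le r\}.
\]
Distances, geodesics and Lipschitz constants refer to $\rho$ unless stated otherwise. The kernel $\Pi$ is reversible for $m$, its entries lie in $\delta\Z$, and
\begin{equation}\label{eq:support}
\Pi(x,y)>0\iff\rho(x,y)\le T .
\end{equation}
By the triangle inequality for $W_p$ and by composing couplings, for all $x,y$ there is a coupling $(X,Y)$ of $\Pi(x,\cdot)$ and $\Pi(y,\cdot)$ with
\begin{equation}\label{eq:contraction}
\|\rho(X,Y)\|_{L^p}\le\rho(x,y).
\end{equation}

For $A\subset V$, let $A^+$ be the set of vertices within distance $T$ of $A$, and let $\partial A=A\cap(V\setminus A)^+$. By~\eqref{eq:support}, a ball of radius $T$ has at most $1/\delta$ vertices. Therefore
\begin{equation}\label{eq:thicken}
m(A^+)\le(q/\delta)\,m(A).
\end{equation}

Let $f:V\to\Z$ be $1$-Lipschitz. The function $\Phi_f=\Pi f-f$ takes values in $\delta\Z\cap[-T,T]$. Call a pair $(x,y)$ \emph{tight} if $f(y)-f(x)=\rho(x,y)$. For a tight pair, the coupling in~\eqref{eq:contraction} satisfies
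\begin{equation}\label{eq:chain}
\rho(x,y)+\Phi_f(y)-\Phi_f(x)=\E[f(Y)-f(X)]\le\E\,\rho(X,Y)\le\|\rho(X,Y)\|_{L^p}\le\rho(x,y).
\end{equation}
Hence $\Phi_f(y)\le\Phi_f(x)$. Call a tight pair \emph{flat} if $\Phi_f(y)=\Phi_f(x)$. If $(x,y)$ is flat, then so is every pair of vertices taken in order along a geodesic from $x$ to $y$. We write $x\to y$ if $(x,y)$ is flat and $\rho(x,y)=T$.

\begin{lemma}\label{lem:flatcomm}
The arcs $x\to y$, with rates $Q=\Pi$, satisfy~\eqref{eq:comm}.
\end{lemma}

\begin{proof}
Let $x\to y$. All terms in~\eqref{eq:chain} are then equal. Since $p>1$, equality in Jensen's inequality forces $\rho(X,Y)$ to be constant. So almost surely
\[
f(Y)-f(X)=\rho(X,Y)=T .
\]
Suppose that $Y\in\Out(y)$. Then $f(X)=f(x)+T$, while $\rho(x,X)\le T$ by~\eqref{eq:support}. So $(x,X)$ and $(X,Y)$ are tight pairs at distance $T$. Moreover $\Phi_f(x)\ge\Phi_f(X)\ge\Phi_f(Y)=\Phi_f(x)$. Thus $x\to X\to Y$, and the event $Y\in Z$ implies $X\in\Mid(x,Z)$. This is the first inequality in~\eqref{eq:comm}. In the same way, $X\in\In(x)$ implies $X\to Y\to y$, which gives the second.
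\end{proof}

This lemma is the only place where $p>1$ is used. The next one shows that flat pairs are abundant. Put $\eta=\delta/(8T)$, and let $m_A$ be the normalized restriction of $m$ to a finite non-empty set $A$.

\begin{lemma}\label{lem:manyflat}
Let $A_0,A_1$ be finite non-empty sets with $m(\partial A_i)\le2\eta\,m(A_i)$. Then there are a $1$-Lipschitz function $f:V\to\Z$ and a coupling $\pi$ of $m_{A_0}$ and $m_{A_1}$ under which the flat pairs have probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $\pi$ minimize the expected distance. By Kantorovich duality there is a $1$-Lipschitz function $f$ on $V$ for which every pair in the support of $\pi$ is tight. Since $\rho$ is integer valued, $\lfloor f\rfloor$ has the same properties, so we may assume that $f$ takes integer values. By reversibility,
\[
\Big|\sum_{A_i}m\,\Phi_f\Big|=\Big|\sum_{x\in A_i,\ y\notin A_i}m(x)\Pi(x,y)(f(y)-f(x))\Big|\le T\,m(\partial A_i).
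\]
Hence $\Phi_f(x)-\Phi_f(y)$ has $\pi$-expectation at most $4T\eta=\delta/2$. This difference is a non-negative multiple of $\delta$, so it vanishes with probability at least $1/2$.
\end{proof}

To find sets of small boundary we need a growth bound.

\begin{lemma}\label{lem:growth}
With $\kappa=2T/\delta+1$, we have $|B_r(x)|\le(1+r)^\kappa$ for all $x$ and all integers $r\ge0$.
\end{lemma}

\begin{proof}
Let $A$ be a non-empty set of vertices at distance exactly $\ell$ from $x$. Put $\rho_A=\rho(\cdot,A)$ and $\varphi(x,A)=\Phi_{\rho_A}(x)$. We show by induction on $\ell+j$ that, for integers $j\ge0$,
\[
\varphi(x,A)\ge T-j\delta\quad\Longrightarrow\quad|A|\le\binom{\ell+j}{j}.
\]
This is trivial for $\ell=0$. Otherwise choose $z$ with $\rho(x,z)=1$ such that $A_1=\{a\in A:\rho(z,a)=\ell-1\}$ is non-empty, and let $A_2=A\setminus A_1$.

The pair $(z,x)$ is tight for $\rho_A$, and $\rho_{A_1}\ge\rho_A$ with equality at $z$. Hence $\varphi(z,A_1)\ge\Phi_{\rho_A}(z)\ge\varphi(x,A)$, and so $|A_1|\le\binom{\ell-1+j}{j}$.

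If $A_2$ is non-empty, then $\rho_{A_2}\ge\rho_A$, with equality at $x$ and strict inequality at $z$. Hence $\varphi(x,A_2)\ge\varphi(x,A)+\delta$. This forces $j\ge1$ and gives $|A_2|\le\binom{\ell+j-1}{j-1}$. Pascal's identity completes the induction.

Finally take $A$ to be a sphere and $j=2T/\delta$, and sum over $\ell\le r$.
\end{proof}

\begin{lemma}\label{lem:folner}
There is an integer $r_0\ge T$ with the following property. If $r\ge r_0$ is an integer and $\Omega\subset V$ meets $B_r(o)$, then for some integer $s\in[r,2r]$ the set $A=\Omega\cap B_s(o)$ satisfies
\[
m(\partial A)\le\eta\,m(A)+m(\partial\Omega\cap B_{2r}(o)).
\]
\end{lemma}

\begin{proof}
A vertex of $\partial A$ lies either in $\partial\Omega$ or outside $B_{s-T}(o)$. So it suffices to find $s$ with $m(\Omega\cap B_{s-T}(o))\ge(1-\eta)\,m(\Omega\cap B_s(o))$. If this fails for every $s=r+jT$ with $1\le j\le r/T$, then $m(B_{2r}(o))\ge(1-\eta)^{-\lfloor r/T\rfloor}$. For large $r$ this contradicts Lemma~\ref{lem:growth}.
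\end{proof}

\subsection{Volume doubling}

Using Lemma~\ref{lem:growth}, fix an integer $J\ge1$ such that $m(B_{TJ}(x))<(1+\delta)^J$ for all $x$. Let $N=5J\delta^{-4}$.

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
Since $B_r(o)=B(o,Rr)$ and balls of bounded radius have bounded measure, it suffices to prove $m(B_{2r}(o))\le C\,m(B_r(o))$ for integers $r\ge4r_0$.

Apply Lemma~\ref{lem:folner} with $\Omega=V$ at the radii $r_0$ and $2r$. We obtain balls $A_0\subset B_{2r_0}(o)$ and $A_1$, with $B_{2r}(o)\subset A_1\subset B_{4r}(o)$, to which Lemma~\ref{lem:manyflat} applies. Let $f$ be the resulting function. The set $Y$ of those $y\in A_1$ that form a flat pair $(x,y)$ with some $x\in A_0$ satisfies $m(Y)\ge m(A_1)/2$.

Let $V_n(x)$ be the set of vertices reached from $x$ by $n$ arcs. These vertices lie at distance exactly $nT$ from $x$. If $(x,y)$ is flat, then a geodesic from $x$ to $y$ shows that $y\in V_n(x)^+$ for $n=\lfloor\rho(x,y)/T\rfloor$. Put $L=\lfloor r/(2T)\rfloor\ge1$. For $x\in A_0$ and $y\in A_1$ we have $\rho(x,y)/T\le6r/T\le24L$. By~\eqref{eq:thicken},
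\[
m(B_{2r}(o))\le2\,m(Y)\le\frac{2q}{\delta}\sum_{x\in A_0}\ \sum_{n\le24L}m(V_n(x)).
\]

For each $x$, the layers $V_n(x)$ form a commutative graph by Lemma~\ref{lem:flatcomm}, and this graph satisfies the assumptions of Theorem~\ref{thm:shadow}. So~\eqref{eq:BG} gives
\[
\sum_{n\le24L}m(V_n(x))\le24^{N+1}\sum_{n\le L}m(V_n(x))\le24^{N+1}m(B_r(o)).
\]
The last step uses $2r_0+LT\le r$. Since $|A_0|\le(1+2r_0)^\kappa$, the proof is complete.
\end{proof}

\subsection{The Poincar\'e inequality}\label{sec:poincare}

We first prove a relative isoperimetric inequality. For $\Omega\subset V$ let $\Sigma(\Omega)=\partial\Omega\cup\partial(V\setminus\Omega)$.

\begin{lemma}\label{lem:iso}
For every $\Omega\subset V$, every $o\in V$ and every integer $r\ge1$,
\[
\min\{m(B_r(o)\cap\Omega),\,m(B_r(o)\setminus\Omega)\}\le Cr\;m(\Sigma(\Omega)\cap B_{6r}(o)).
\]
\end{lemma}

\begin{proof}
Let $a$ denote the left side, and let $\Sigma=\Sigma(\Omega)\cap B_{6r}(o)$. We may assume $a>0$, and then $\Sigma$ is non-empty. The claim is therefore clear if $r<r_0$, and it is also clear if $m(\Sigma)\ge\eta a$.

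In the remaining case, apply Lemma~\ref{lem:folner} to $\Omega$ and to $V\setminus\Omega$. This gives sets $A_0\subset\Omega\cap B_{2r}(o)$ and $A_1\subset B_{2r}(o)\setminus\Omega$ with
\[
m(A_i)\ge a,\qquad m(\partial A_i)\le2\eta\,m(A_i).
\]
Let $f$ and $\pi$ be given by Lemma~\ref{lem:manyflat}, and put $h=\lfloor4r/T\rfloor$.

Form a graph on $V\times\{0,\dots,h\}$, with measure $m$ on each layer. Draw an arc from $(x,t)$ to $(y,t+1)$ if $x\to y$, with the rates given by $\Pi$, and also if $x=y$, with both rates equal to $1$. We check the first inequality in~\eqref{eq:comm}; the second is symmetric. For an arc with $x=y$, the set $Z$ itself, placed one layer earlier, consists of midpoints. For an arc with $x\to y$, the part $Z\setminus\{y\}$ is handled by Lemma~\ref{lem:flatcomm}. If $y\in Z$, then $x$ is an additional midpoint, reached at rate $1$.

Keep only the vertices lying on directed paths from $A_0\times\{0\}$ to $A_1^+\times\{h\}$. The result is a finite commutative graph. Each of these paths starts in $\Omega$, moves by at most $T$ at each step, stays in $B_{6r}(o)$, and ends within distance $T$ of $V\setminus\Omega$. So it meets $\Sigma\times\{0,\dots,h\}$. By Lemma~\ref{lem:cut} there is a separating set $(S_0\times\{0\})\cup(S_1\times\{h\})$ with
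\[
m(S_0)+m(S_1)\le(h+1)\,m(\Sigma).
\]

Let $(x,y)\in A_0\times A_1$ be flat. Follow a geodesic from $x$ to $y$ for $\lfloor\rho(x,y)/T\rfloor\le h$ arcs and then wait. This is a path from $(x,0)$ to some $(y',h)$ with $\rho(y',y)<T$. Hence $x\in S_0$ or $y\in S_1^+$. Therefore
\[
\frac12\le m_{A_0}(S_0)+m_{A_1}(S_1^+)\le\frac q{\delta a}\,\big(m(S_0)+m(S_1)\big)\le\frac{5qr}{\delta a}\,m(\Sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
Let $c$ be a median of $g$ on $B_r(o)$. Apply Lemma~\ref{lem:iso} to the sets $\{g>t\}$ and integrate over $t$. A vertex $x$ lies in $\Sigma(\{g>t\})$ for a set of $t$ of length at most $2|\nabla_{RT}g|(x)$. Thus
\[
\sum_{B_r(o)}|g-c|\,m\le Cr\sum_{B_{6r}(o)}|\nabla_{RT}g|\,m .
\]
We now return to the metric $d$. The quantity $|\nabla_{RT}g|(x)$ is at most the sum of $|\nabla_1g|$ over $B(x,RT)$. By part (i) and the Cauchy--Schwarz inequality, there is a constant $\sigma\ge1$ such that every ball $B=B(x,r)$ satisfies
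\[
\frac1{m(B)}\sum_B|g-g_B|\,m\le Cr\Big(\frac1{m(B(x,\sigma r))}\sum_{B(x,\sigma r)}|\nabla_1g|^2m\Big)^{1/2}.
\]
For a doubling measure, the validity of this inequality on all balls implies the same inequality with the $L^2$ mean on the left and with $5\sigma$ in place of $\sigma$~\cite[Theorem~5.1]{HK}. This gives (ii) with $B(x,2r)$ replaced by $B(x,\sigma'r)$, for a constant $\sigma'\ge 2$.

It remains to reduce the dilation, which is standard. For $r\le4\sigma'$, inequality (ii) follows from the connectedness and bounded size of $B$. For larger $r$, put $s=r/(2\sigma')$, and let $\mathcal E$ be the sum on the right of (ii). For $y\in B$, the $\sigma'$-dilate of $B(y,2s)$ lies in $B(x,2r)$, and $m(B(y,s))$ is comparable to $m(B)$. So if $y,y'\in B$ and $d(y,y')\le s$, the means of $g$ over $B(y,s)$ and $B(y',s)$ differ by at most $Cr(\mathcal E/m(B))^{1/2}$. Every $y\in B$ is joined to $x$ by a bounded number of such steps, and a bounded number of the balls $B(y,s)$ cover $B$. Summing over this cover proves (ii).
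\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:harnack}]
Delmotte's theorem~\cite[Theorem~1.7]{Del} applies to reversible kernels with $P(x,y)\ge\alpha>0$ whenever $d(x,y)\le1$. It states that the two conclusions of Theorem~\ref{thm:main} together are equivalent to the Gaussian bounds in (i), and also to the parabolic Harnack inequality. Here $\alpha=1/q$. The elliptic inequality is the time-independent case.

For (iii), let $\ell$ be the diameter. Part (i) gives $P^{\ell^2}(x,y)\ge c\,m(y)/m(V)$, so the mixing and relaxation times are at most $C\ell^2$. Conversely, let $d(x,y)=\ell$. By doubling, the balls of radius $\ell/3$ about $x$ and $y$ each carry a fixed proportion of $m(V)$. So $d(x,\cdot)$ has variance at least $c\ell^2$, and the spectral gap is at most $C\ell^{-2}$. This bounds the relaxation time, and hence the mixing time, from below.
\end{proof}

\subsection{Transport maps and the curvature criteria}

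\begin{proof}[Proof of Theorem~\ref{thm:criteria}]
(i) Let $d(x,y)\le R$, and let $\phi:A\to B(x,1)$ be a transport map of defect zero. We may delete from $A$ any $z$ with $z=y$ or $\phi(z)=x$, and the map remains a transport map of defect zero. Give probability $1/(2D)$ to each of the following pairs:
\begin{itemize}
\item $(\phi(z),z)$ for $z\in A$;
\item $(x,z)$ for neighbours $z$ of $y$ outside $A$;
\item $(z,y)$ for neighbours $z$ of $x$ outside $\phi(A)$.
\end{itemize}
There are at most $2D$ such pairs. Put the remaining probability on $(x,y)$. This couples $P(x,\cdot)$ and $P(y,\cdot)$, and all pairs used are at distance at most $R$.

(ii) Let $d(x,y)\le R$, and let $Z\subset B(y,1)\setminus B(x,R)$ be non-empty. The function $g=(2-d_R(\cdot,Z))_+$ satisfies $g(x)=0$, $g(y)=1$ and $\|\nabla_Rg\|_\infty=1$. Differentiating the assumed inequality at $t=0$ gives $\Delta g(y)\le\Delta g(x)$. Since $R\ge2$, we have $g\ge1$ on $B(y,1)$, so $\Delta g(y)=|Z|$. On the other hand, $\Delta g(x)$ is the number of vertices of $B(x,1)$ within distance $R$ of $Z$. By Hall's theorem a $y\to x$ transport map exists. By symmetry so does an $x\to y$ transport map, and (i) applies.

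(iii) The two marginals take values in $\frac1q\Z$ and the cost is integer valued, so the optimal transport cost lies in $\frac1q\Z$. On an edge of positive curvature there is therefore a coupling with $\E\,d(X,Y)\le1-1/q$. As $d(X,Y)\le3$,
\[
\E\,d(X,Y)^p\le3^{p-1}(1-1/q)\le1
\]
for some $p=p(q)>1$. The remaining edges are covered by the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BG}]
By Theorem~\ref{thm:criteria} (i) we are in the setting of Section~\ref{sec:flat} with $T=1$ and $m\equiv1$, and~\eqref{eq:contraction} holds with $p=\infty$. Take the spheres of $\rho$ about $o$ as layers, all pairs at $\rho$-distance one in consecutive layers as arcs, and $Q=\Pi$.

Let $x\to y$ be an arc, and couple $\Pi(x,\cdot)$ and $\Pi(y,\cdot)$ so that $\rho(X,Y)\le1$. If $Y\in\Out(y)$, then $X$ is within distance one of both $x$ and $Y$, so $x\to X\to Y$. Likewise $X\in\In(x)$ implies $X\to Y\to y$. Thus the whole layered graph is commutative. By Lemma~\ref{lem:growth} it satisfies the assumptions of Theorem~\ref{thm:shadow}, and~\eqref{eq:BG} gives the claim with $n=N+1$.
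\end{proof}

\end{document}
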